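\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\wt}{\widetilde}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{{\rm Re}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Spectral determination of polynomial potentials]
{Spectral determination of generic polynomial potentials in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $-\Delta+V$ on $\R^d$, $d\geq2$, where $V$ is a real or complex elliptic polynomial of even degree
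$m\geq4$. We prove that, outside a closed set of measure zero, a real $V$ is determined by its spectrum up to a
Euclidean motion. Among potentials with nonsingular leading form, the exceptions lie in an algebraic hypersurface and
finitely many heat invariants suffice. Consequently, a complex potential off this hypersurface can have real spectrum
only if it is real or $\mathcal{PT}$-symmetric after a complex motion. The proof studies the primes in the
denominators of the heat invariants.
\end{abstract}

\maketitle

\section{\bf Introduction and results}

The subject of this paper is the inverse spectral problem for anharmonic oscillators with several degrees of freedom.
We show that one spectrum determines a generic polynomial potential, in every dimension $d\geq 2$ and every even
degree $m\geq4$. No symmetry is assumed, and there is no semiclassical parameter.

Consider the eigenvalue problem
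\begin{equation}\label{problem}
-\Delta\psi+V(x)\psi=E\psi,\quad \psi\in L^2(\R^d),\qquad V=F+u_1+\dots+u_m,
\end{equation}
where $F$ and $u_j$ are complex forms of degrees $m$ and $m-j$. We call $V$ {\it elliptic} if $\Re F>0$ on
$\R^d\setminus\{0\}$. We call $F$ {\it nonsingular} if $\nabla F\neq0$ on $\C^d\setminus\{0\}$. A {\it complex
motion} is a map $x\mapsto Ox+c$ with $O\in O(d,\C)$ and $c\in\C^d$.

For elliptic $V$ the spectrum consists of eigenvalues $E_n$, which we repeat according to algebraic multiplicity, and
\begin{equation}\label{heat}
\sum_n e^{-tE_n}\sim(4\pi t)^{-\frac d2}\sum_{k=0}^\infty A_k(V)\,t^{\frac{k-d}{m}},\qquad t\to0^+
\end{equation}
(see Lemma \ref{basic}; compare \cite{Fucci,HR}). The {\it heat invariants} $A_k(V)$ vanish for odd $k$. They play
the part that the coefficients of the Bohr--Sommerfeld formula play in one variable.

Shin \cite{Shin1} proved that on a half-line the first $m+2$ Bohr--Sommerfeld coefficients determine a monic
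polynomial potential and the Robin boundary condition. He deduced that the spectrum is real only when these data are
real. In \cite{Shin2} he obtained analogous results for certain boundary conditions in the complex plane, with
$\mathcal{PT}$-symmetry in place of reality. These proofs are triangular: each new term of the expansion brings in one
new coefficient of the potential. In several variables this method fails. The single number $A_j$ involves the whole
form $u_j$, half of the $A_j$ are zero, and the unknown leading form enters transcendentally.

Here is our main result.

\begin{theorem}\label{main}
Let $d\geq2$ and let $m\geq4$ be even. There are an integer $N$ and a nonzero polynomial $D$ in the coefficients of
$V$, with integer coefficients, with the following properties. Let $V$ be elliptic of degree $m$ with $D(V)\neq0$, and
let $r$ be any even integer. Then the leading form of $V$ is nonsingular, and:
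\begin{itemize}
\item[(i)] If $\wt V$ is elliptic of degree $m$ with nonsingular leading form, and
$$A_k(\wt V)=A_k(V)\quad\text{for all $k\leq N$ with $k\equiv r\pmod m$},$$
then $\wt V=V\circ\gamma$ for a unique complex motion $\gamma$. If $V$ and $\wt V$ are real, so is $\gamma$.
\item[(ii)] The common kernel at $V$ of the differentials $dA_k$, $k\equiv r\pmod m$, is the tangent space to the
orbit of $V$ under complex motions.
\end{itemize}
\end{theorem}

For instance, $D(V)\neq0$ whenever the coefficients of $V$ are algebraically independent. For real potentials the
restrictions on the degree and the leading form of $\wt V$ can be removed.

\begin{theorem}\label{real}
Let $d\geq2$ and let $m\geq4$ be even. The set of real elliptic polynomials of degree $m$ on $\R^d$ has an open dense
subset $\mathcal G$ of full measure with the following property. If $V\in\mathcal G$, if $\wt V$ is any real elliptic
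polynomial on $\R^d$, and if their spectra agree apart from finitely many eigenvalues, then $\wt V(x)=V(Ox+c)$ with
$O\in O(d,\R)$ and $c\in\R^d$.
\end{theorem}

Some exceptional set is needed in general; see the remark at the end of Section \ref{cons}. Our proof does not give
$D$ or $N$ explicitly.

Let us compare these theorems with earlier work. Among smooth potentials one spectrum is not enough, as McKean and
Trubowitz \cite{MT} showed for the harmonic oscillator on the line. The principal uniqueness theorems for wells in
$\R^d$ use the spectra of $-\hbar^2\Delta+V$ for a family of values $\hbar\to0$; see the survey \cite{DH}. Guillemin
and Uribe \cite{GU} and Hezari \cite{Hezari} recover analytic wells under symmetry assumptions, and Datchev, Hezari
and Ventura \cite{DHV} treat radial potentials. The recent preprints \cite{Wei,Gen} give generic semiclassical results
with less symmetry. For $\hbar=1$ there is the work of Eskin, Ralston and Trubowitz \cite{ERT} on periodic potentials.
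We know of no earlier result that recovers a general polynomial potential from one spectrum in any dimension
$d\geq2$, even for quartics in the plane. The statement closest in form to ours is Wolpert's theorem \cite{Wolpert}
that a generic compact Riemann surface is determined by its spectrum.

The idea of the proof is as follows. One has $A_k=\int_{\R^d}a_ke^{-F}dy$ for certain polynomials $a_k$. If we knew
these integrals over {\it all} complex contours, the triangular structure would return. The spectrum supplies only one
contour. However, for a large prime $p$, the polynomials $a_k$ with $k$ near $p$ and $2p$ have $p$ in their
denominators, and their polar parts reproduce the beginning of the series on new contours. For generic $V$, the primes
$p\equiv1$ and $p\equiv-1\pmod m$ together produce all contours.

Several tools are borrowed. The twisted de Rham complex and its $p$-adic study go back to Dwork \cite{Dwork}. The
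operators that change the contour are $p$-curvatures; see \cite{Katz} and \cite[\S9]{PS}. Differentiating a
hypothetical correspondence in order to prove generic injectivity is the method of generic Torelli theorems
\cite{Donagi}.

The plan is the following. Section \ref{cons} derives Theorem \ref{real} and a criterion for real spectrum from
Theorem \ref{main}. Section \ref{series} sets up the heat series, and Section \ref{denom} examines its denominators.
Section \ref{irred} passes from one contour to all contours. Theorem \ref{main} is proved in Section \ref{proof}. The
Appendix computes two terms of the heat series.

\section{\bf Spectral consequences of the main result}\label{cons}

Since $m\geq4$, we can fix $r\in\{0,2\}$ so that the exponents $\frac{k-d}m-\frac d2$ with $k\equiv r\pmod m$ are not
integers. Adding, deleting or changing finitely many eigenvalues alters the left side of \eqref{heat} by an entire
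function of $t$. It therefore leaves these $A_k$ unchanged, and Theorem \ref{main} gives the following.

\begin{corollary}\label{spec}
Let $V,\wt V$ be elliptic of degree $m$, with nonsingular leading forms, and let $D(V)\neq0$. If their spectra agree
apart from finitely many eigenvalues, then $\wt V=V\circ\gamma$ for a complex motion $\gamma$, which is real if $V$
and $\wt V$ are real.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{real}]
For real potentials $A_0>0$, so the leading exponent in \eqref{heat} determines the degree. Let
$\mathcal V\subset\R^n$ be the open convex set of real elliptic polynomials of degree $m$. Let $R(V)$ be the
discriminant of $F$, and put $\Sigma=\{V\in\mathcal V:R(V)=0\}$. By Corollary \ref{spec} it remains to exclude
$\wt V\in\Sigma$.

Off $\Sigma$, the orbits of the Euclidean group have dimension $\kappa=d(d+1)/2$, because the forms $\partial_iF$ and
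$x_j\partial_iF$ are linearly independent (Lemma \ref{coh}). By Theorem \ref{main}(ii), we can choose $n-\kappa$ of
the $A_k$ with $k\equiv r$ to form a real analytic map $\mathbf A:\mathcal V\to\R^{n-\kappa}$ that is a submersion at
one point, hence almost everywhere.

At a regular point of $\mathbf A$ outside $\Sigma$, the kernel of $d\mathbf A$ is the tangent space to the orbit, so
$dR$ vanishes on this kernel. By continuity, $dR$ vanishes on $\ker d\mathbf A$ at all regular points. Near each of
them, therefore, $R=f\circ\mathbf A$ with $f$ analytic and not identically zero. Together with Sard's theorem, this
shows that $\mathbf A(\Sigma)$ is a null set. Hence so is $\mathcal E=\mathbf A^{-1}(\mathbf A(\Sigma))$.

By Lemma \ref{basic}(iii) and polar coordinates, each $A_k$ is a combination, with polynomial coefficients, of
integrals $\int_{S^{d-1}}y^\alpha F^{-(d+|\alpha|)/m}$. Parameter integrals of semialgebraic functions are definable
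in the structure $\R_{\rm an,exp}$ \cite{CLR}, which is o-minimal \cite{DM}. So $\mathcal E$ is a definable null set,
and its closure is null. Take $\mathcal G=\mathcal V\setminus(\overline{\mathcal E}\cup\{D=0\})$.
\end{proof}

The next corollary says that, off the hypersurface $D=0$, a real spectrum is always explained by an antilinear
symmetry.

\begin{corollary}\label{PT}
Let $V$ be elliptic of degree $m$ with $D(V)\neq0$. Suppose that all but finitely many eigenvalues are real or occur
in conjugate pairs. Then there are a complex motion $\gamma$ and a splitting $x=(x',x'')\in\R^q\times\R^{d-q}$,
$0\leq q\leq d$, such that $W=V\circ\gamma$ satisfies
$$\overline{W(x',x'')}=W(x',-x''),\qquad x\in\R^d.$$
\end{corollary}

\begin{proof}
The potential $\overline{V(\bar x)}$ has the eigenvalues $\overline{E_n}$. By Corollary \ref{spec},
$V(\sigma x)=\overline{V(x)}$ for a map $\sigma x=O\bar x+c$ with $O\in O(d,\C)$. The complex motion $\sigma^2$ fixes
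$V$, so it is the identity by the uniqueness in Theorem \ref{main}(i). Thus the fixed set of $\sigma$ is a translate
$x_0+T$ of a real form $T$ of $\C^d$, on which $x\cdot x$ is real and nondegenerate. Choose an orthogonal basis $v_j$
of $T$ with $v_j\cdot v_j=1$ for $j\leq q$ and $v_j\cdot v_j=-1$ for $j>q$. Then
$\gamma x=x_0+\sum_{j\leq q}x_jv_j+\sum_{j>q}ix_jv_j$ has the required property.
\end{proof}

The polynomials with any one of these symmetries are a real form of the coefficient space, so $D\neq0$ for almost all
of them.

\begin{remark}
{\rm Let $m\geq8$ be divisible by $4$, let $w(x)=x^{m/2}+x$, and put
$$V_\pm=w(x_1)^2\pm w'(x_1)+x_2^m+\dots+x_d^m.$$
The operators $-\partial^2+w^2\pm w'$ on the line are the two products of $\partial+w$ and its adjoint. Neither factor
has a kernel in $L^2(\R)$, so $V_+$ and $V_-$ are isospectral. A motion relating them would fix the origin, since both
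have $u_1=0$ and a nonsingular leading form. But $V_\pm(0)=\pm1$.}
\end{remark}

\section{\bf The heat series and its contours}\label{series}

This section collects standard facts in the form in which we need them. Let $S_j$ be the space of forms of degree $j$
in $y=(y_1,\dots,y_d)$. For $F\in S_m$ define the commuting operators $\cD_iq=\partial_iq-(\partial_iF)q$, and put
$$H_F=\C[y]\Big/\sum_i\cD_i\C[y].$$
We write $[q]$ for the class of $q$.

\begin{definition}
{\rm A {\it contour} for $F$ is a linear functional $\ell$ on polynomials with $\ell(\cD_iq)=0$ for all $i$ and $q$;
that is, an element of $H_F^*$.}
\end{definition}

If $\Re F>0$ on $\R^d\setminus\{0\}$, then $q\mapsto\int_{\R^d}qe^{-F}dy$ is a contour.

\begin{lemma}\label{coh}
Let $F$ be nonsingular, let $J$ be the ideal $(\partial_1F,\dots,\partial_dF)$, and let $\mathcal B$ be a monomial
basis of $\C[y]/J$.
\begin{itemize}
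\item[(i)] If $[q]=0$, then the leading form of $q$ lies in $J$. The set $\mathcal B$ is a basis of $H_F$, and
$\dim H_F=\mu:=(m-1)^d$. The forms $\partial_iF$, $y_j\partial_iF$ are linearly independent.
\item[(ii)] There is an integer polynomial $\delta$ on $S_m$, with $\delta(F)\neq0$, with the following property. If a
ring $R\subset\C$ contains the coefficients of a form $F'$ and $1/\delta(F')$, then
$R[y]=R\mathcal B\oplus\sum_i\cD_iR[y]$, where $\cD_i$ is formed with $F'$.
\end{itemize}
\end{lemma}

\begin{proof}
The $\partial_iF$ form a regular sequence. So $\dim\C[y]/J=\mu$, and every relation $\sum q_i\partial_iF=0$ has the
form $q_i=\sum_jr_{ij}\partial_jF$ with $r_{ij}=-r_{ji}$. This gives the last claim in (i).

Write $0\neq q=\sum\cD_iq_i$ with $n=\max\deg q_i$ minimal. If the parts of degree $n$ of the $q_i$ formed such a
relation, then replacing $q_i$ by $q_i+\sum_j\cD_jr_{ij}$ would lower $n$. Hence the leading form of $q$ lies in $J$,
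and $\mathcal B$ is independent in $H_F$. It spans, by induction on the degree, because
$[q\,\partial_iF]=[\partial_iq]$.

For (ii), the same induction works once $\mathcal B$ spans $R[y]$ modulo the partials of $F'$. It is enough to ensure
this in degrees up to one more than the largest degree in $\mathcal B$. This is done by inverting finitely many
minors, which we choose to be nonzero at $F$. Then $F'$ is nonsingular, and the sum is direct by (i).
\end{proof}

In particular, $q\mapsto[q]$ is injective in degrees $\leq m-2$, and its kernel on $S_{m-1}$ is spanned by the
$\partial_iF$. By (ii), the $H_F$ form an algebraic vector bundle, defined over $\Q$, on the set of nonsingular forms.

It is convenient to let the metric vary. A {\it pair} is $X=(g,V)$, where $V=F+u_1+\dots+u_m$ and $g$ is a complex
symmetric matrix. We put $\Delta_g=\sum g_{ij}\partial_i\partial_j$. An invertible affine map $\gamma x=Lx+c$ carries
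$X$ to $(L^{-1}gL^{-T},V\circ\gamma)$, and we call these two pairs {\it equivalent}.

Let $B_\tau$, $0\leq\tau\leq1$, be the Brownian bridge with covariance $2g(\min(\tau,\tau')-\tau\tau')$. For complex
$g$, expectations of polynomials in $B$ are defined by Wick's rule. Put
$$U(y)=s^mV(y/s)=F+su_1+\dots+s^mu_m.$$
The {\it heat series} of $X$ is the formal power series
\begin{equation}\label{adef}
a=\sum_{k\geq0}a_k(y)s^k=e^{F(y)}\,\E\exp\left[-\int_0^1U\left(y+s^{\frac{m+2}2}B_\tau\right)d\tau\right].
\end{equation}
Each $a_k$ is a polynomial in $y$ and in the coordinates of $X$, with rational coefficients. We write $a(X)$ when we
wish to show the pair, and a tilde marks the objects attached to a second pair $\wt X$.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] If $u_j$ has weight $j$ and $g$ has weight $m+2$, then $a_k$ is homogeneous of weight $k$. Its monomials
in $y$ have degrees $\equiv-k\pmod m$.
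\item[(ii)] A linear change $L$ of the pair replaces $a_k$ by $a_k\circ L$. A translation does not change $[a_k]$.
\item[(iii)] If $g=I$ and $V$ is elliptic, then \eqref{heat} holds with $A_k=\int_{\R^d}a_ke^{-F}dy$.
\end{itemize}
\end{lemma}

\begin{proof}
The weights and the effect of $L$ can be read off from \eqref{adef}. So can the invariance under
$(s,y)\mapsto(\zeta s,\zeta y)$ for $\zeta^m=1$, which gives the degrees. Translation by $c$ replaces $U(y)$ by
$U(y+sc)$. It therefore replaces $a$ by $\exp(s\sum c_i\cD_i)a$, which has the same class.

For (iii), the kernel of $e^{t(\Delta-V)}$ is given by the Feynman--Kac formula \cite{Simon}, and is dominated by the
kernel for $\Re V$. So the semigroup is Hilbert--Schmidt, hence of trace class, and its trace is the integral of the
kernel over the diagonal. Lidskii's theorem and the substitution $t=s^m$, $x=y/s$ give
$$\sum_ne^{-tE_n}=(4\pi t)^{-\frac d2}s^{-d}\int_{\R^d}\E\exp\left[-\int_0^1U\left(y+s^{\frac{m+2}2}B_\tau\right)
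d\tau\right]dy.$$
For $0\leq s\leq1$ we have $\Re U(y)\geq c|y|^2-C$ with $c>0$. Let $\bar B=\int_0^1B_\tau d\tau$. By Jensen's
inequality, each $s$-derivative of the exponential is bounded by $\exp(-c|y+s^{(m+2)/2}\bar B|^2)$ times a polynomial
in $|y|$ and $\sup|B|$. The integral of the expectation of this bound is uniformly bounded in $s$, so Taylor's formula
applies.
\end{proof}

From \eqref{adef} and Lemma \ref{WK} in the Appendix we obtain $a_0=1$ and
\begin{equation}\label{tri}
\begin{split}
[a_j]&=-[u_j]+[\text{a polynomial in }u_1,\dots,u_{j-1}],\qquad 1\leq j\leq m,\\
[a_{m+2}]&=-\tfrac1{12}[\Delta_gF]+[\text{a polynomial in }u_1,\dots,u_m].
\end{split}
\end{equation}
For a nonsingular $F$, fix a complement in $S_{m-1}$ of the span of the $\partial_iF$. We call a pair {\it
normalized} if $u_1$ lies in this complement. Translation by $c$ adds $c\cdot\nabla F$ to $u_1$, so every pair has a
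unique normalized translate. Solving \eqref{tri} successively gives the following.

\begin{lemma}\label{trilemma}
Fix a nonsingular $F$ for which $h\mapsto\Delta_hF$ is injective on symmetric matrices. On normalized pairs with
leading form $F$, the map $X\mapsto[a(X)]$ is injective and has injective differential.
\end{lemma}

\section{\bf Denominators of the heat series}\label{denom}

In this section we locate the first occurrences of a prime $p$ in the denominators of $a$, and we use them to produce
new contours.

\begin{lemma}\label{integral}
For every odd prime $p$, the coefficients of $s^k$ with $k<3p-3$ in $e^{su_1+s^2u_2}a$ are polynomials in $y$ and $X$
with $p$-integral coefficients.
\end{lemma}

\begin{proof}
Define a formal power series $\Phi$ in $t$ by
$$e^{-\Phi(t,y,z)}=\E\exp\left[-t\int_0^1V\left(y+\tau z+\sqrt t\,B_\tau\right)d\tau\right].$$
When $g>0$ and $V$ is elliptic, this is the small-time expansion of the quotient of the kernels of
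$e^{t(\Delta_g-V)}$ and $e^{t\Delta_g}$ at $(y+z,y)$. The heat equation gives
$$(t\partial_t+z\cdot\nabla)\Phi=t\left(V(y+z)+\Delta_g\Phi-\nabla\Phi\cdot g\nabla\Phi\right),$$
where the spatial derivatives are taken in $z$. In each order this identity is polynomial in $X$, so it holds for all
$X$. Let $\Phi_e$ be the part of degree $e$ in $g$. Then $(t\partial_t+z\cdot\nabla)\Phi_0=tV(y+z)$, and for $e\geq1$
$$(t\partial_t+z\cdot\nabla)\Phi_e=t\Big(\Delta_g\Phi_{e-1}-\sum_{i+j=e-1}\nabla\Phi_i\cdot g\nabla\Phi_j\Big).$$
By induction, $\Phi_e$ contains only powers $t^n$ with $1\leq n\leq 2e+1$.

We claim that the coefficient of $t^nz^\alpha$ in $\Phi_e$ is $p$-integral if $2e+|\alpha|\leq p-2$. Indeed, the
corresponding coefficient on the right side involves only coefficients of $z^{\alpha'}$ in $\Phi_{e'}$ with $e'<e$ and
$2e'+|\alpha'|\leq2e+|\alpha|$. It is then divided by $n+|\alpha|$, which lies between $1$ and $p-1$. The claim
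follows by induction on $e$.

Now
$$a=\exp\Big[-\sum_{j=1}^ms^ju_j\Big]\exp\Big[-\sum_{e\geq1}\Phi_e(s^m,y/s,0)\Big].$$
In the second factor, the part of degree $e$ in $g$ is divisible by $s^{(m+2)e}$, by \eqref{adef}. It is $p$-integral
for $e<(p-1)/2$, and $(m+2)(p-1)/2\geq3p-3$. Finally, $\exp[-\sum_{j\geq3}s^ju_j]$ is $p$-integral modulo $s^{3p}$.
\end{proof}

We call $X$ {\it generic} if its coordinates are algebraically independent over $\Q$. For the rest of this section and
the next, $X$ is generic, $K\subset\C$ is a finite extension of $\Q(X)$, and $\wt X$ is a pair over $K$ with $\wt F$
nonsingular. Cohomology and contours are taken over $K$. ``Almost all'' primes means all but finitely many.

Write $K=\Q(X)(\theta)$ with $\theta$ integral over $\Z[X]$. Let $\Z[X]_{(p)}$ be the localization of $\Z[X]$ at the
prime ideal $(p)$, and put
$$\cO=\Z[X]_{(p)}[\theta].$$
This ring is free over $\Z[X]_{(p)}$ on the powers $\theta^j$, $0\leq j<[K:\Q(X)]$. Each element of $K$ lies in $\cO$
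for almost all $p$. In particular, Lemma \ref{coh}(ii) applies over $\cO$ to $F$ and $\wt F$ for almost all $p$. A
contour with values in $\cO$, or in $\cO/p\cO$, is then freely determined by its values on a monomial basis.

\begin{definition}
{\rm A finite tuple $b=\sum b_ks^k$ of series in $K[y][[s]]$ is {\it admissible} for $X$ if, for almost all $p$, the
coefficients of $s^k$ with $k<3p-3$ in $e^{su_1+s^2u_2}b$ lie in $\cO[y]$. Admissibility for $\wt X$ is defined in the
same way.}
\end{definition}

By Lemma \ref{integral}, $a$ is admissible. So are its multiples by elements of $K[y]$, and its derivatives with
respect to the pair in any direction defined over $K$. The same holds for $\wt a$.

Let $b,\wt b$ be admissible tuples of equal length for $X,\wt X$, and put
$$\cW=\{(\ell,\wt\ell)\in H_F^*\oplus H_{\wt F}^*:\ \ell(b)=\wt\ell(\wt b)\}.$$
To treat both sides at once we work in the product ring $K[y]\times K[y]$. A couple $\lambda=(\ell,\wt\ell)$ acts on it
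by $\lambda(q,\wt q)=\ell(q)-\wt\ell(\wt q)$. We set
$$\mathbf b=(b,\wt b),\qquad \mathbf u_j=(u_j,\wt u_j),\qquad T_j=\mathbf u_j^p,$$
and $\lambda T$ denotes the functional $q\mapsto\lambda(Tq)$. Let $\cW_\cO$ consist of the elements of $\cW$ that take
values in $\cO$ on $\cO[y]\times\cO[y]$. Congruences between functionals refer to their values on this ring.

\begin{lemma}\label{poles}
For almost all $p$, the following hold for every $\lambda\in\cW_\cO$.
\begin{itemize}
\item[(i)] $\lambda T_1$ is congruent modulo $p$ to an element of $\cW_\cO$.
\item[(ii)] If $\lambda',\lambda''\in\cW_\cO$ satisfy $\lambda'\equiv\lambda T_1$ and $\lambda''\equiv\lambda'T_1$
modulo $p$, then
$$\nu=\lambda T_2+\frac1{2p}\left(\lambda T_1^2-2\lambda'T_1+\lambda''\right)$$
has values in $\cO$ and is congruent modulo $p$ to an element of $\cW_\cO$.
\end{itemize}
\end{lemma}

\begin{proof}
The space $\cW$ is defined by finitely many linear equations $\lambda(\mathbf b_i)=0$, $0\leq i\leq n_0$. A row
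reduction of this system over $K$ is valid over $\cO$ for almost all $p$. Hence every couple of contours modulo $p$
that annihilates $\mathbf b_0,\dots,\mathbf b_{n_0}$ lifts to $\cW_\cO$. We take $p>n_0+3$.

The Artin--Hasse series $\exp(z+z^p/p+z^{p^2}/p^2+\cdots)$ and its reciprocal have $p$-integral coefficients
\cite[Ch.\ IV]{Koblitz}. Applying this with $z=s\mathbf u_1$ and $z=s^2\mathbf u_2$, we get
\begin{equation}\label{AH}
\mathbf b\equiv\left(1+\frac{s^pT_1}p+\frac{s^{2p}T_1^2}{2p^2}+\frac{s^{2p}T_2}p\right)\sum_kI_ks^k\pmod{s^{3p-3}},
\end{equation}
where the $I_k$ have coefficients in $\cO$, and $I_k=\mathbf b_k$ for $k<p$.

Let $i\leq n_0$. Applying $\lambda$ to the coefficient of $s^{p+i}$ in \eqref{AH} gives
\begin{equation}\label{first}
\lambda(I_{p+i})+\frac1p\lambda(T_1\mathbf b_i)=0.
\end{equation}
Thus $\lambda T_1$ annihilates $\mathbf b_i$ modulo $p$. It is a couple of contours modulo $p$, because a $p$-th power
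commutes with $\cD_j$ modulo $p$. This proves (i).

In (ii), $\nu$ has values in $\cO$ because the bracket equals
$(\lambda T_1-\lambda')T_1-(\lambda'T_1-\lambda'')$. Write $\partial_jT_1=pv$, where
$v=\mathbf u_1^{p-1}\partial_j\mathbf u_1$. Integration by parts gives
$$\lambda(T_1^2\cD_jq)=-2p\,\lambda(T_1vq),\qquad\lambda'(T_1\cD_jq)=-p\,\lambda'(vq).$$
Hence $\nu(\cD_jq)\equiv-(\lambda T_1-\lambda')(vq)\equiv0$, so $\nu$ is a couple of contours modulo $p$.

Next, apply $p\lambda$ to the coefficient of $s^{2p+i}$ in \eqref{AH}. This gives
$$\lambda(T_1I_{p+i})+\frac1{2p}\lambda(T_1^2\mathbf b_i)+\lambda(T_2\mathbf b_i)\equiv0\pmod p.$$
The first term is congruent to $\lambda'(I_{p+i})$, which equals $-\frac1p\lambda'(T_1\mathbf b_i)$ by \eqref{first}
for $\lambda'$. Since $\lambda''(\mathbf b_i)=0$, we obtain $\nu(\mathbf b_i)\equiv0$. This proves (ii).
\end{proof}

\section{\bf From one contour to all contours}\label{irred}

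We keep the notation of Section \ref{denom}. The following theorem is the main step of the paper.

\begin{theorem}\label{all}
Let $X$ be generic and let $b,\wt b$ be admissible. Then the space
$$\cW_1=\{\ell\in H_F^*:\ \ell(b)=\wt\ell(\wt b)\text{ for some }\wt\ell\in H^*_{\wt F}\}$$
is either $0$ or $H_F^*$.
\end{theorem}

We need a lemma that separates the monomials of $u_1^p$ and $u_2^p$.

\begin{lemma}\label{separate}
Let $c_1,\dots,c_n$ be some of the coordinates of $X$, and let $K_0$ be the field generated by the others. Let
$\mathcal U\subset K$ be a finite-dimensional $K_0$-subspace. For almost all $p$ the following holds: if
$z_0,\dots,z_n\in\mathcal U$ and $z_0+\sum c_i^pz_i\in p\cO$, then every $z_i$ lies in $p\cO$.
\end{lemma}

\begin{proof}
Choose $0\neq h\in\Z[X]$ and $n_1$ so that all elements of $h\mathcal U$, written in the basis $\theta^j$, have
coordinates in $K_0[c]$ of degree at most $n_1$. For almost all $p$, the element $h$ is a unit of $\cO$. By Gauss's
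lemma, an element of $K_0[c]$ lies in $p\Z[X]_{(p)}$ if and only if all its coefficients do. For $p>n_1$, no two of
$hz_0,\,c_1^phz_1,\dots,c_n^phz_n$ have a monomial in $c$ in common.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Let $F_0=y_1^m+\dots+y_d^m$ and $\mathcal Q=\{0,\dots,m-2\}^d$. Apply Lemma \ref{coh}(ii) to $F_0$, with
$\mathcal B=\{y^\alpha:\alpha\in\mathcal Q\}$. Since $F$ is generic, $\delta(F)\neq0$, and the classes
$e_\alpha=[y^\alpha]$ form a basis of $H_F$. Let $M_\beta(F)$ be the matrix of
$$e_\alpha\mapsto[y^{\alpha+p\beta}],\qquad\alpha\in\mathcal Q.$$
It depends on $p$, and its entries lie in $\Z[F,1/\delta]$. Throughout the proof, $\beta$ is a multi-index with
$|\beta|\in\{m-1,m-2\}$.

{\it Step 1}: We show that $\cW_1$ is stable modulo $p$ under every $M_\beta$.

Choose a basis $w_i$ of $\cW_1$ in echelon form, so that $w_i(y^{\alpha_j})$ is $1$ for $i=j$ and $0$ otherwise, for
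suitable $\alpha_j\in\mathcal Q$. For a functional $\phi$ put $\Pi\phi=\sum_i\phi(y^{\alpha_i})w_i$. For almost all
$p$, each $w_i$ is the first component of an element of $\cW_\cO$. Therefore, if $\phi$ is congruent to the first
component of some $\lambda\in\cW_\cO$, then $\phi\equiv\Pi\phi$. Moreover, we may then change $\lambda$ by an element
of $p\cW_\cO$ so that its first component is exactly $\Pi\phi$.

Fix $w=w_i$ and $\alpha\in\mathcal Q$, and put
$$z_\beta=\big(wM_\beta-\Pi(wM_\beta)\big)(y^\alpha).$$
Let $c_\beta$ be the coefficient of $y^\beta$ in $V$. We have $u_1^p\equiv\sum_{|\beta|=m-1}c_\beta^py^{p\beta}$, so
Lemma \ref{poles}(i) gives $\sum_{|\beta|=m-1}c_\beta^pz_\beta\in p\cO$. All $z_\beta$ lie in the $\Q(F)$-span of the
products of at most two of the numbers $w_j(y^{\alpha'})$, $\alpha'\in\mathcal Q$. This span does not depend on $p$.
Lemma \ref{separate} yields $z_\beta\in p\cO$ for $|\beta|=m-1$.

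Now use Lemma \ref{poles}(ii), choosing $\lambda,\lambda',\lambda''$ with first components $w$, $w'=\Pi(wu_1^p)$ and
$w''=\Pi(w'u_1^p)$. With $\phi=\frac1{2p}(wu_1^{2p}-2w'u_1^p+w'')$ we get
$$(\phi-\Pi\phi)(y^\alpha)+\sum_{|\beta|=m-2}c_\beta^pz_\beta\in p\cO.$$
The first term lies in the $\Q(F,u_1)$-span of the products of at most four of the numbers $w_j(y^{\alpha'})$. Lemma
\ref{separate}, applied to the coefficients of $u_2$, yields $z_\beta\in p\cO$ for $|\beta|=m-2$.

{\it Step 2}: We specialize to $F_0$.

Suppose that $\cW_1$ is neither $0$ nor $H_F^*$. Then
$$\mathfrak a=\{M\in{\rm Mat}_\mu(\Q(F)):\ \cW_1M\subset\cW_1\}$$
is a proper subalgebra. It is defined by the equations $(w_iM-\Pi(w_iM))(y^\alpha)=0$. Expand these in the basis
$\theta^j$, clear denominators, and expand in monomials in the coordinates of $g,u_1,\dots,u_m$. We obtain a finite
linear system for $\mathfrak a$ with coefficients in $\Z[F]$. By Step 1, the $M_\beta(F)$ satisfy this system modulo
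$p$, identically in $F$, for almost all $p$.

Restrict to a line $F_0+\tau F_1$, with $F_1$ an integer form, on which the system has its generic rank. By Cramer's
rule, a basis of $\mathfrak a$ restricts to a basis of the solutions over $\Q(\tau)$, so these solutions again form an
algebra. Replace the system by one that is equivalent over $\Q(\tau)$, has coefficients in $\Z[\tau]$, and has
independent rows at $\tau=0$. Every solution at $\tau=0$ extends to a solution regular at $0$. Hence the solutions at
$\tau=0$ form a proper subalgebra $\mathfrak a_0\subset{\rm Mat}_\mu(\Q)$. Since $\delta(F_0)\neq0$, the matrices
$M_\beta(F_0)$ satisfy the equations of $\mathfrak a_0$ modulo $p$ for almost all $p$.

{\it Step 3}: We compute $M_\beta(F_0)$.

In each variable separately, the relations in $H_{F_0}$ are $[y^{m-1}]=0$ and $[y^{n+m}]=\frac{n+1}m[y^n]$. Let
$p\equiv\pm1\pmod m$ and $0\leq n\leq m-2$. In reducing $y^{n+p}$, all the numerators that occur lie between $1$ and
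$n+p+1-m\leq p-1$. So $[y^{n+p}]$ is a $p$-adic unit times $[y^{n\pm1}]$ if $0\leq n\pm1\leq m-2$, and is zero
otherwise. Thus $M_\beta(F_0)$ sends $e_\alpha$ to a unit times $e_{\alpha\pm\beta}$ if
$\alpha\pm\beta\in\mathcal Q$, and to zero otherwise.

Fix $\beta$ and the sign, and consider the elements of $\mathfrak a_0$ that vanish outside the positions
$(\alpha\pm\beta,\alpha)$. Suppose that the entry in one of these positions vanished on this whole subspace. It would
then be a rational combination of the equations of the subspace. So it would vanish modulo $p$ on $M_\beta(F_0)$ for
all large $p\equiv\pm1$. This is impossible, since there are infinitely many such primes. Hence $\mathfrak a_0$
contains matrices $N^\pm_\beta$ that send $e_\alpha$ to a nonzero multiple of $e_{\alpha\pm\beta}$ if
$\alpha\pm\beta\in\mathcal Q$, and to zero otherwise.

{\it Step 4}: These matrices generate the full matrix algebra.

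Let $\beta_i$ be $m-2$ times the $i$-th unit vector. Then $\prod_iN^-_{\beta_i}\prod_iN^+_{\beta_i}$ is a nonzero
multiple of the matrix unit $E_{00}$.

Every $\alpha\in\mathcal Q$ can be joined to $0$ inside $\mathcal Q$ by steps $\pm\beta$. If $|\alpha|\geq m-2$,
subtract some $\beta$ with $|\beta|=m-2$. If $0<|\alpha|<m-2$, first add some $\beta$ with $|\beta|=m-2$, which is
possible because $d\geq2$, and then subtract some $\beta'$ with $|\beta'|=m-1$. In both cases $|\alpha|$ decreases.

Multiplying $E_{00}$ by the $N_\beta^\pm$ along these paths, we obtain all $E_{\alpha0}$ and $E_{0\alpha}$. So
$\mathfrak a_0={\rm Mat}_\mu(\Q)$, a contradiction.
\end{proof}

\section{\bf Proof of Theorem \ref{main}}\label{proof}

We begin with two properties of a generic form. Here $F''$ is the Hessian matrix, and $h,G$ are symmetric matrices.

\begin{lemma}\label{genF}
Let the coefficients of $F$ be algebraically independent.
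\begin{itemize}
\item[(i)] If $\Delta_hF=0$, then $h=0$.
\item[(ii)] If $[\tr(GF''hF'')]=0$ for all $h$, then $G=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Both are Zariski open conditions defined over $\Q$, the second on the set of nonsingular forms. So it suffices to give
one example of each. For (i), we have
$$\Delta_h|y|^m=m|y|^{m-4}\left((\tr h)|y|^2+(m-2)\,y\cdot hy\right),$$
which vanishes only for $h=0$. For (ii), take a real nonsingular $F$ close to $|y|^m$, so that $F''>0$ on
$\R^d\setminus\{0\}$. With $h=\bar G$, the trace is the squared Hilbert--Schmidt norm of $(F'')^{1/2}G(F'')^{1/2}$. Its
integral against $e^{-F}$ is positive unless $G=0$.
\end{proof}

\begin{theorem}\label{generic}
Let $X$ be generic, and let $\ell$, $\wt\ell$, $\wt X$, $\dot X$ below be defined over the algebraic closure of
$\Q(X)$. Let $0\neq\ell\in H_F^*$.
\begin{itemize}
\item[(a)] $\ell(a)\neq0$. In other words, the $[a_k]$ span $H_F$.
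\item[(b)] If $\dot X$ is a tangent vector at $X$ with $\ell(\dot a-\dot Fa)=0$, then $\dot X$ is tangent to the
equivalence class of $X$.
\item[(c)] If $\wt F$ is nonsingular and $\ell(a)=\wt\ell(\wt a)$ for a contour $\wt\ell$, then $\wt X$ is equivalent
to $X$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose $K$ to contain all the data. For (a), apply Theorem \ref{all} with $b=a$, $\wt X=X$ and $\wt b=0$. Since
$[a_0]=[1]\neq0$, we have $\cW_1\neq H_F^*$, and so $\cW_1=0$.

For (b), the same theorem with $b=\dot a-\dot Fa$ gives $[\dot a-\dot Fa]=0$. The constant term says that
$[\dot F]=0$. By Lemma \ref{coh}, $\dot F=My\cdot\nabla F$ for a matrix $M$, and $\tr M=0$ because
$[My\cdot\nabla F]=(\tr M)[1]$. The tangent vector produced by the linear changes $e^{\epsilon M}$ also satisfies
$[\dot a-\dot Fa]=0$, since for it $\dot a-\dot Fa=\sum_i\cD_i((My)_ia)$. After subtracting it and an infinitesimal
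translation, we may apply Lemma \ref{trilemma} at the normalized translate of $X$. This proves (b).

We prove (c) in four steps.

{\it Step 1}: We construct an isomorphism $\Theta:H_F\to H_{\wt F}$ and make it constant.

By Theorem \ref{all}, every series $\ell(a)$ with $\ell\in H_F^*$ has the form $\wt\ell(\wt a)$. By (a) these series
form a space of dimension $\mu=\dim H_{\wt F}$. So the correspondence between $\ell$ and $\wt\ell$ is bijective, and
there is an isomorphism $\Theta$ over $K$ with
\begin{equation}\label{Theta}
\Theta[a(X)]=[a(\wt X)].
\end{equation}

Let $\partial$ be the derivative with respect to one of the coordinates of $g,u_1,\dots,u_m$, extended to $K$. It acts
on $H_F$, because $\partial F=0$. The operator $\wt\nabla=\partial-(\partial\wt F)$ commutes with the $\cD_i$ of
$\wt F$, so it acts on $H_{\wt F}$. Then $\Xi=\Theta^{-1}\wt\nabla\Theta-\partial$ is a $K$-linear endomorphism of
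$H_F$. Enlarge $K$ to contain an eigenvalue $\rho$ of $\Xi$, and take
$$b=(a,\ \partial a+\rho a),\qquad\wt b=(\wt a,\ \wt\nabla\wt a).$$
These tuples are admissible. By (a) and \eqref{Theta}, their space $\cW_1$ is $\{\ell:\ell(\Xi-\rho)=0\}$, which is
not zero. So $\Xi=\rho$ by Theorem \ref{all}; that is,
\begin{equation}\label{flat}
\wt\nabla\Theta=\Theta(\partial+\rho).
\end{equation}
Since $\Theta[1]=[1]$, this gives $[\partial\wt F+\rho]=0$. By Lemma \ref{coh}, $\partial\wt F$ is a linear
combination of the $y_j\partial_i\wt F$, so it is tangent to the $GL_d(\C)$-orbit of $\wt F$.

Regard the elements of $K$ as germs of algebraic functions at $X$. From now on keep $F$ fixed, and let
$(g,u_1,\dots,u_m)$ vary in a small ball. The orbits of nonsingular forms all have dimension $d^2$, so they are the
leaves of a foliation, and $\wt F$ stays in one leaf. After a linear change $L$ of $\wt X$, depending holomorphically
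on the parameters, we may therefore assume that $\wt F$ is constant.

We compose $\Theta$ with the corresponding map $[q]\mapsto[q\circ L]$. This preserves \eqref{Theta}. It also preserves
\eqref{flat}, with a new scalar $\rho$: the terms arising from $\partial L$ add up to
$$My\cdot\nabla(q\circ L)-(q\circ L)\,My\cdot\nabla(\wt F\circ L),\qquad M=L^{-1}\partial L,$$
whose class is $-(\tr M)[q\circ L]$. Now \eqref{flat} reads $\partial\Theta=\rho\Theta$ for the matrix of $\Theta$,
and $\Theta[1]=[1]$ forces $\rho=0$. So $\Theta$ is constant.

{\it Step 2}: We show that $\wt X$ is a polynomial function of $X$.

Normalize $\wt X$ by a translation. By \eqref{tri}, \eqref{Theta} and induction on $j$,
$$\wt u_j=L_ju_j+\text{a homogeneous polynomial of weight $j$ in }u_1,\dots,u_{j-1},$$
where $L_j$ is linear and $[L_ju]=\Theta[u]$. Here and below, a polynomial in the $u_i$ means a polynomial in their
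coefficients. In the same way, $[\Delta_{\wt g}\wt F]-\Theta[\Delta_gF]$ is a polynomial of weight $m+2$ in the $u_j$.

If $g$ alone varies, Lemma \ref{genF}(i) shows that the image of $h\mapsto[\Delta_h\wt F]$ has dimension $d(d+1)/2$.
So this map is injective, and
$$\wt g=L_0g+\text{a homogeneous polynomial of weight $m+2$ in }u_1,\dots,u_m,$$
with $L_0$ invertible.

Write these formulas as $\wt X=\Psi(X)$. In each order in $s$, the identity $\Theta[a(X)]=[a(\Psi(X))]$ is polynomial.
So it holds for all pairs with leading form $F$. On normalized pairs each $L_j$ is injective, hence bijective. Thus
$\Psi$ is a triangular polynomial bijection between the normalized pairs for $F$ and for $\wt F$, and both $\Psi$ and
$\Psi^{-1}$ preserve weights.

{\it Step 3}: We evaluate $\Psi$ on linear perturbations.

Let $\wt Y=(0,\wt F+\eta\cdot y)$. Its only nonzero component of positive weight has weight $m-1$. Hence
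$$Y:=\Psi^{-1}(\wt Y)=(G,\ F+\xi\cdot y),\qquad L_{m-1}(\xi\cdot y)=\eta\cdot y.$$
We claim that $G=0$. For $m>4$ this is clear, since $m-1$ does not divide $m+2$.

Let $m=4$. Denote by $\partial_h$ and $\partial_w$ the derivatives with respect to $g$ and $u_2$, in the directions $h$
and $w\in S_2$, and put
$$\Omega(h,w)=\partial_h[a]-\frac{s^4}{12}\,\partial_w[a].$$
Given $h$, choose $w$ with $L_2w=\Delta_{L_0h}\wt F$. By Lemma \ref{quartic}, $\Omega(L_0h,L_2w)=0$ at $\wt Y$.

The differential of $\Psi$ at $Y$ takes the directions $h$ and $w$ to the directions $L_0h$ and $L_2w$, with no other
components. Indeed, the components of $\Psi$ have weights $1,2,3,4,6$, while the monomials $gu_3^n$ and $u_2u_3^n$ have
weights $6+3n$ and $2+3n$. Therefore $\Omega(h,w)=0$ at $Y$. Lemma \ref{quartic} gives first $w=\Delta_hF$ and then
$[\tr(GF''hF'')]=0$. Since $h$ is arbitrary, $G=0$ by Lemma \ref{genF}(ii).

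{\it Step 4}: We identify the two pairs.

The heat series of $Y$ and $\wt Y$ are now $\exp(-s^{m-1}\xi\cdot y)$ and $\exp(-s^{m-1}\eta\cdot y)$. Hence
$$\Theta[(\xi\cdot y)^n]=[(\eta\cdot y)^n]\quad\text{for all $\xi$ and $n$}.$$
After a constant linear change of $\wt X$ we may assume that $\eta=\xi$. Powers of linear forms span $\C[y]$, so
$\Theta[q]=[q]$ for every polynomial $q$.

In particular, $\partial_iF$ has class zero in $H_{\wt F}$. So $\partial_iF=\sum_jM_{ij}\partial_j\wt F$ with
constants $M_{ij}$. The class of $y_j\partial_iF$ is $I_{ij}[1]$ in $H_F$, where $I$ is the identity matrix, and it is
$M_{ij}[1]$ in $H_{\wt F}$. Thus $M=I$, $\wt F=F$, and $\Theta$ is the identity. By \eqref{Theta} and Lemma
\ref{trilemma}, the pairs $X$ and $\wt X$ now differ by a translation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The quadruples $(X,\ell,\wt X,\wt\ell)$ with $F,\wt F$ nonsingular form an algebraic variety over $\Q$, on which the
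functions $\ell(a_k)-\wt\ell(\wt a_k)$ are regular. By Hilbert's basis theorem, there is an $N$ such that their
vanishing for $k\leq N$ implies their vanishing for all $k$. The equations in (a) and (b) of Theorem \ref{generic}
likewise reduce to finitely many.

Let $\mathcal Z$ be the set of complex pairs $X$ for which $F$ is singular, or for which one of (a), (b), (c) fails for
some complex data. By Chevalley's theorem, $\mathcal Z$ is constructible and defined over $\Q$. If it contained a
generic $X$, the Nullstellensatz would provide such data algebraic over $\Q(X)$, contrary to Theorem \ref{generic}. So
its Zariski closure is a proper subvariety defined over $\Q$. This subvariety is invariant under linear changes. It
cannot contain the slice $g=I$, whose orbit is dense. Hence there is a nonzero integer polynomial $D$ such that
$(I,V)\notin\mathcal Z$ whenever $D(V)\neq0$.

Let $V$ be elliptic with $D(V)\neq0$. Define
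$$\ell(y^\alpha)=\int_{\R^d}y^\alpha e^{-F}dy\quad\text{if }|\alpha|\equiv-r\pmod m,\qquad
\ell(y^\alpha)=0\quad\text{otherwise}.$$
This is a contour, since $\cD_i$ lowers degrees by one modulo $m$. To see that $\ell\neq0$, take $j\geq0$ with
$j\equiv-r\pmod m$; then $j$ is even. If $\ell=0$, the holomorphic function $F'\mapsto\int y_1^je^{-F'}dy$ would have
zero Taylor series at $F$. It would then vanish on the convex set of elliptic forms, which is false at $|y|^m$.

Define $\wt\ell$ in the same way from $\wt F$. By Lemma \ref{basic}, $\ell(a_k)$ equals $A_k(V)$ if $k\equiv r$, and
is zero otherwise. So the hypothesis of (i) gives $\ell(a)=\wt\ell(\wt a)$. By (c), the pairs $(I,V)$ and $(I,\wt V)$
are equivalent, which means that $\wt V=V\circ\gamma$ for a complex motion $\gamma$.

For uniqueness, suppose that $x\mapsto Ox+c$ fixes $V$. Then $F\circ O=F$ and $[a_k\circ O]=[a_k]$ for all $k$. By
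(a), $O$ acts trivially on $H_F$, hence on linear forms, so $O=I$. Then $c\cdot\nabla F=0$, so $c=0$. If $V$ and
$\wt V$ are real, then also $\wt V=V\circ\bar\gamma$, and so $\gamma=\bar\gamma$. This proves (i).

Finally, $\ell(\dot a_k-\dot Fa_k)$ equals $dA_k(\dot V)$ if $k\equiv r$, and is zero otherwise. If all these vanish,
then by (b) the vector $(0,\dot V)$ comes from an infinitesimal affine map. This map preserves $g=I$, so it is an
infinitesimal motion. Conversely, the $dA_k$ vanish on infinitesimal real motions, hence on complex ones by linearity.
This proves (ii).
\end{proof}

\appendix
\section{\bf Computing the first two quantum corrections}

The following is a form of the Wigner--Kirkwood expansion. We derive it by the centroid method of Feynman and Hibbs
\cite{FH}.

\begin{lemma}\label{WK}
Let $\epsilon=s^{m+2}$. Then
\begin{multline*}
[a]=\Big[e^{F-U}\Big(1-\frac\epsilon{12}\Delta_gU+\frac{\epsilon^2}{288}\left((\Delta_gU)^2-\Delta_g^2U\right)\\
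+\frac{\epsilon^2}{720}\tr(gU''gU'')+\cdots\Big)\Big],
\end{multline*}
where the omitted terms have degree at least $3$ in $\epsilon g$.
\end{lemma}

\begin{proof}
As in Lemma \ref{basic}(ii), a formal translation of $y$ does not change the class. So in \eqref{adef} we may replace
$B_\tau$ by $C_\tau=B_\tau-\bar B$. This process has $\int_0^1C_\tau d\tau=0$ and covariance
$g\,\chi(|\tau-\tau'|)$, where $\chi(x)=x^2-x+\frac16$. Note that $\chi(0)=\frac16$ and
$\iint\chi(|\tau-\tau'|)^2d\tau\,d\tau'=\frac1{180}$.

Write
$$\int_0^1U(y+\sqrt\epsilon\,C_\tau)\,d\tau=U+\epsilon W_2+\epsilon^{3/2}W_3+\epsilon^2W_4+\cdots.$$
Odd moments vanish, and Wick's rule gives
$$\E W_2=\frac{\Delta_gU}{12},\qquad\E W_4=\frac{\Delta_g^2U}{288},\qquad
\E W_2^2=\frac{(\Delta_gU)^2}{144}+\frac{\tr(gU''gU'')}{360}.$$
The inner bracket in the lemma is $1-\epsilon\,\E W_2+\epsilon^2(\frac12\E W_2^2-\E W_4)+\cdots$.
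\end{proof}

\begin{lemma}\label{quartic}
Let $m=4$, and let $\Omega(h,w)=\partial_h[a]-\frac{s^4}{12}\partial_w[a]$ be evaluated at a pair $(G,F+\xi\cdot y)$.
Then
\begin{align*}
\Omega(h,w)&=\frac{s^6}{12}[w-\Delta_hF]+O(s^7),\\
\Omega(h,\Delta_hF)&=\frac{s^{12}}{360}[\tr(GF''hF'')]+O(s^{13}).
\end{align*}
If $G=0$, then $\Omega(h,\Delta_hF)=0$ identically.
\end{lemma}

\begin{proof}
Here $U''=F''$, and $\partial_wU=s^2w$. Put $f=e^{-s^3\xi\cdot y}$. Lemma \ref{WK} gives
\begin{align*}
\partial_h[a]&=\Big[f\Big(-\frac{s^6}{12}\Delta_hF+\frac{s^{12}}{144}(\Delta_GF\,\Delta_hF-\Delta_G\Delta_hF)\\
&\hspace{5cm}+\frac{s^{12}}{360}\tr(GF''hF'')+\cdots\Big)\Big],\\
\frac{s^4}{12}\partial_w[a]&=\Big[f\Big(-\frac{s^6}{12}w+\frac{s^{12}}{144}(w\,\Delta_GF-\Delta_Gw)+\cdots\Big)\Big].
\end{align*}
The omitted terms are $O(s^{18})$ and vanish when $G=0$. Subtracting gives all three claims.
\end{proof}

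\end{document}
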